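\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cL}{\mathcal L}
\newcommand{\fF}{\mathfrak F}\newcommand{\fq}{\mathfrak q}\newcommand{\fn}{\mathfrak n}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\len}{length}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

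\begin{document}

\title[Quadratic twists over $\Z_2$-extensions]{Almost all quadratic twists have minimal rank over the $\Z_2$-extension of an abelian field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_\infty$ be the cyclotomic $\Z_2$-extension of an abelian number field, and let $E/\Q$ be an elliptic curve whose mod $2$ representation is surjective over $F_\infty$. The reduction of $E$ at $2$ is arbitrary, and complex multiplication is allowed. We prove that, for $100\%$ of squarefree $d$, the $2$-power Selmer groups of $E^{(d)}$ twisted by the characters of $\Gal(F_\infty/\Q)$ of order greater than two are all finite. Combined with known results on real characters, this shows that $100\%$ of the quadratic twists of $y^2+y=x^3+2$ have analytic and algebraic rank one over every nontrivial layer of the $\Z_2$-extension of $\Q$, satisfy the full Birch--Swinnerton-Dyer conjecture there, and have infinite Tate--Shafarevich group in the limit.
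\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $\Q_\infty=\bigcup_n\Q_n$ be the $\Z_2$-extension of $\Q$, and write $E^{(d)}$ for the twist of an elliptic curve $E$ by $\Q(\sqrt d)$. Following work of Kurihara \cite{Ku} and Kurihara--Otsuki \cite{KO}, Deng and Li \cite{DL} studied the curve $E:y^2+y=x^3+2$. They took $m=pq$, where $p\equiv q\equiv7 \bmod 12$ are distinct primes with
\[a_pa_q\ \text{odd},\qquad \Big(\frac{-2p}{q}\Big)=1,\qquad 3\nmid h(-q)h(-6pq).\]
They proved that $E^{(m)}$ has analytic and algebraic rank zero over $\Q$ and one over each $\Q_n$ with $n\ge1$, and that $\Sha(E^{(m)}/\Q_\infty)[2]$ is infinite.

The last two conditions serve to produce a Heegner point, which the $2$-converse theorems of \cite{FW,OA1} now supply. The first condition is more serious. It keeps the $\lambda$-invariants from growing under the twist (compare Adachi \cite{Ad1,Ad2}), and it confines $m$ to a set of density zero, however many prime factors are allowed. This suggests a version of Goldfeld's conjecture for towers.

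\begin{ques}
Do almost all quadratic twists of $E$ have the smallest rank permitted by root numbers in all layers of a cyclotomic $\Z_2$-extension at once?
\end{ques}

Here ``almost all'' refers to natural density among squarefree $d$, ordered by $|d|$. Over a multiquadratic field such as $\Q_1$, minimality follows from Smith's theorem \cite{Sm3} and the $2$-converse theorem \cite{OA1}. The higher layers involve infinitely many twists of $E$ that are not self-dual, and those theorems do not apply to them.

\subsection{Main Results}
Let $F/\Q$ be a finite abelian extension and $F_\infty=F\Q_\infty$. Let $E/\Q$ be an elliptic curve such that
\begin{equation}\label{H}
\Gal(F_\infty(E[2])/F_\infty)\simeq S_3.
\end{equation}
Equivalently, $E(\Q)[2]=0$ and $\sqrt{\Delta_E}\notin F_\infty$. For a finite order character $\eta:\Gal(F_\infty/\Q)\to\overline\Q_2^\times$, let $\Sel(d,\eta)$ be the Bloch--Kato Selmer group of $E^{(d)}[2^\infty]\otimes\Z_2[\eta](\eta)$ over $\Q$.

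\begin{thm}\label{main}
Assume \eqref{H}. For almost all squarefree $d$ the following hold.
\begin{enumerate}
\item[(i)] $\Sel(d,\eta)$ is finite for every $\eta$ with $\eta^2\ne1$. Every point of $E^{(d)}(F_\infty)$ is defined over the maximal multiquadratic subfield of $F_\infty$.
\item[(ii)] For every number field $\fF\subset F_\infty$, the group $\Sha(E^{(d)}/\fF)[2^\infty]$ is finite. The rank of $E^{(d)}(\fF)$ is the number of characters $\chi$ of $\Gal(\fF/\Q)$ such that $\chi^2=1$ and $E^{(d)}\otimes\chi$ has root number $-1$.
\item[(iii)] If $E$ has complex multiplication, then for every such $\fF$ the analytic and algebraic ranks of $E^{(d)}/\fF$ agree, $\Sha(E^{(d)}/\fF)$ is finite, and the Birch--Swinnerton-Dyer formula holds.
\end{enumerate}
\end{thm}

\begin{thm}\label{main2}
Let $E$ be the curve $y^2+y=x^3+2$. For almost all squarefree $d$,
\[\ord_{s=1}L(E^{(d)}/\Q_n,s)=1=\rank E^{(d)}(\Q_n)\qquad\text{for all }n\ge1.\]
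Each $\Sha(E^{(d)}/\Q_n)$ is finite of the conjectured order, its $2$-rank tends to infinity with $n$, and $\Sha(E^{(d)}/\Q_\infty)[2]$ is infinite. If moreover $d>0$ and $d\equiv1\bmod12$, both ranks over $\Q$ are zero.
\end{thm}

Thus all the conclusions of \cite{DL} hold for $100\%$ of the positive squarefree $m\equiv1\bmod 12$. The new assertion is Theorem \ref{main}(i), whose proof uses neither Smith's theorem nor any converse theorem. The other assertions are deduced from it with the results quoted in Section \ref{s6}, which include the recent preprints \cite{OA1,OA2}. We do not treat curves for which \eqref{H} fails, and without complex multiplication we do not prove that $L(E^{(d)},\eta,1)\neq0$. Being statistical, the theorems give no information on a prescribed $d$.

\subsection{Idea for the Proofs}
Twisting by suitable primes whose Frobenius has order $3$ on $E[2]$ preserves $2$-Selmer groups \cite{MR3}. It changes the Cassels--Tate pairing by a Frobenius symbol, as shown by Smith \cite{Sm1} and Morgan \cite{Mo}. Following the strategy of \cite{Sm2}, we arrange the twists in product sets. There are then three steps.
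\begin{itemize}
\item For fixed $\eta$, one matrix over a group ring presents all the Selmer groups in a product set (compare \cite{MR2,KN}). Its $j$-th difference modulo $2^{j+1}$ is again a Frobenius symbol. By the Cauchy--Schwarz inequality, a Selmer group is then unlikely to survive many successive descents. For $\eta$ of order $4$ this symbol degenerates, and we work modulo $2^{j+2}$.
\item When $\eta$ has large order, the Cassels--Tate pairing alone gives a bound that can be summed over all orders up to a power of $\log|d|$.
\item The remaining characters are controlled by Iwasawa theory. At a good supersingular prime, the behaviour of the local condition along the tower is known from \cite{Ku,Sp}. We obtain a substitute for every reduction type from the reciprocity law of Cherbonnier and Colmez \cite{CC}.
\end{itemize}

\subsection{Layout of the Paper}
Section \ref{s2} fixes notation. Section \ref{s3} constructs the Frobenius symbols and applies them to the Cassels--Tate pairing. Section \ref{s4} treats a fixed character, Section \ref{s5} treats characters of very large order, and Section \ref{s6} proves the two theorems. Appendix A deals with characters of order $4$, and Appendix B proves the form of the Chebotarev theorem that we use.

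\section{Notation and Preliminaries}\label{s2}

\subsection{General Setting}
Fix $E$ and $F$ satisfying \eqref{H}. Implied constants may depend on them. Let $N$ be an even integer divisible by the bad primes of $E$ and the primes ramified in $F$. We choose $N$ so that the primes above it generate the class group of each quadratic subfield of $F$. Let $\cP$ be the set of primes $\ell\nmid N$ that split completely in $F$ and whose Frobenius has order $3$ on $E[2]$. This set has positive density.

Given $\eta$, put $\cO=\Z_2[\eta]$. Let $\pi$ be a uniformizer, $\kappa$ the residue field and $e$ the ramification index. Note that $\#\kappa\ll1$. Fix an $\cO$-generator $\lambda$ of $\Hom(\cO,\Z_2)$. It makes $\cO(\eta^{-1})$ the dual of $\cO(\eta)$.

Let $R$ be a $\Z_2$-lattice on which $G_\Q$ acts through a finite group, and let $T=T_2(E^{(d)})\otimes R$. The local condition on a finite quotient of $T$ is always the image of $H^1_f(\Q_v,T)$. These conditions are functorial in $R$, and those for dual lattices are exact annihilators. For $R=\cO(\eta)$, the condition on $T/\pi^a$ is also the preimage of that on $T/\pi^{a+1}$ under multiplication by $\pi$ (see \cite{MR1}). By \eqref{H}, none of the modules below has global invariants. Hence $\Sel(d,\eta)[\pi^a]$ is the Selmer group of $T/\pi^a$. In the Greenberg--Wiles formula the factors at $2$ and $\infty$ cancel and the others are $1$, so
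\begin{equation}\label{GW}
\#\Sel(d,\eta)[\pi^a]=\#\Sel(d,\eta^{-1})[\pi^a]\qquad(a\ge1).
\end{equation}

If $\ell\in\cP$ and the decomposition group at $\ell$ acts on $R$ through a $2$-group, then all local cohomology groups at $\ell$ of all subquotients of $T$ vanish. Let $S$ contain $\infty$, the divisors of $N$, and the divisors of $d$ outside $\cP$. It follows that
\[\dim_\kappa\Sel(d,\eta)[\pi]\ll\#S.\]
It also follows that $\Sel(d,\eta)[2]$ is unchanged if $d$ is multiplied by a product of primes of $\cP$ that is a square at every place of $S$.

\subsection{Cells}
Let $X$ be large, and put $\cL=\log\log X$ and $\delta_X=\exp(-(\log X)^{0.01})$. Fix $h\ge1$. Cut the range between $\exp((\log X)^{0.9})$ and $\exp((\log X)^{0.95})$ into intervals $(Y,2^{1/h}Y]$, and colour them cyclically with $h$ colours.

Let $d_0$ be squarefree, with $|d_0|\le X$ and at most $2\cL$ prime factors. Let $S$ consist of $\infty$ and the divisors of $Nd_0$. In each interval, partition the primes of $\cP\setminus S$ according to their image in $\prod_{v\in S}\Q_v^\times/\Q_v^{\times2}$. Call a part \emph{large} if it has at least $Y\exp(-\cL^2)$ elements. A \emph{cell of dimension $h$} is a set
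\[d_0P_1\cdots P_h=\{d_0\ell_1\cdots\ell_h:\ \ell_i\in P_i\},\]
where $P_i$ is a large part of colour $i$.

\begin{lem}\label{cells}
If a set of squarefree integers has proportion at most $\delta$ in every cell of dimension $h$, then it has at most $(8\delta+o(1))X$ elements in $[-X,X]$. This remains true if each partition is refined into $\exp(O(\cL))$ parts.
\end{lem}

\begin{proof}
Let $\Sigma_i$ be the sum of $1/\ell$ over the primes of $\cP$ of colour $i$, so that $\Sigma_i\to\infty$. By the Tur\'an--Kubilius inequality, all but $o(X)$ of the $d$ have at most $2\cL$ prime factors and at least $\frac12\prod\Sigma_i$ factorizations $d_0\ell_1\cdots\ell_h$ with $\ell_i\in\cP$ of colour $i$. If $\ell_i$ lies in the interval starting at $Y_i$, then $|d_0|\le X/\prod Y_i$. There are at most $4X\prod\Sigma_i$ tuples satisfying this inequality. Apart from a proportion $o(1)$, which comes from parts that are not large, the relevant tuples are partitioned into cells. The bound follows.
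\end{proof}

\subsection{An Averaged Chebotarev Density Theorem}
Put $F'=F(\sqrt{\Delta_E})$. Fix a large constant $A$ and put $D=\cL^A$. For an Artin character $\rho$ of $F'$, let $m(\rho)$ be the product of the primes $\ell\nmid N$ above which $\rho$ ramifies. Call $\rho$ \emph{admissible} if it is irreducible of degree greater than one, $m(\rho)\le X^2$, and $\rho$ factors through a Galois extension $L/F'$ of degree at most $D$ which is a $2$-extension of $F(E[2])$.

Let $Q$ be a set of primes of $F'$ above $\cP\cap(Y,2^{1/h}Y]$, for one of our intervals. An admissible $\rho$ is \emph{bad for $Q$} if
$|\sum_{\fq\in Q}\rho(\Fr_\fq)|\ge\delta_XY$,
where ramified primes are omitted. The following is proved in Appendix B.

\begin{prop}\label{cheb}
Let $X$ be sufficiently large.
\begin{enumerate}
\item[(1)] For any $Q$, the characters bad for $Q$ give at most $\exp((\log X)^{1/5})$ values of $m(\rho)$.
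\item[(2)] If $Q$ consists of all primes above $\cP\cap(Y,2^{1/h}Y]$, each of these values exceeds $\exp((\log X)^{1/4})$.
\end{enumerate}
\end{prop}

Call $d$ \emph{exceptional} if it is divisible by one of the values in (2), for $h=1$ and some interval. There are $o(X)$ exceptional $d$ with $|d|\le X$.

\section{Governing Functions and Cassels--Tate Pairings}\label{s3}

\subsection{Governing Functions}
Let $K$ be $\Q$ or a quadratic subfield of $F$. We also write $S$ and $\cP$ for the places of $K$ above these sets. Let $B$ be a finite commutative $\F_2$-algebra with a linear form $\lambda:B\to\F_2$. Let $\Psi:\Gal(\Q^{\rm ab}/K)\to B^\times$ be a character, unramified outside $S\cup\cP$, whose restriction to $G_F$ has $2$-power order. The Weil pairing and $\lambda$ give a pairing $\langle\ ,\ \rangle$ between
\[W=E[2]\otimes B(\Psi)\quad\text{and}\quad W'=E[2]\otimes B(\Psi^{-1}).\]
Let $x\in Z^1(G_K,W)$ and $y\in Z^1(G_K,W')$ be unramified outside $S\cup\cP$, and assume that $x\cup y=d\varepsilon$ for a cochain $\varepsilon:G_K\to\F_2$. Let $\mathfrak b$ be a principal ideal of $B$ such that $y$ has values in $E[2]\otimes\mathfrak b$.

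For $v\in\cP$ there is a unique $a_v\in W$ with $x|_{G_v}=da_v$, and $\varepsilon_v=\varepsilon+a_v\cup y$ is a character of $G_v$. For each $v\notin S$ there is a quadratic character of $G_K$ ramified at $v$ and otherwise only in $S$. Adding finitely many of these to $\varepsilon$, we arrange that $\varepsilon_v$ is unramified for $v\in\cP\setminus S$, and that $\varepsilon$ vanishes on inertia outside $S\cup\cP$. As in \cite[\S3]{Mo}, put
\[f(g)=\varepsilon(g)+\langle(g-1)^{-1}x(g),y(g)\rangle\]
for those $g\in G_F$ that have order $3$ on $E[2]$.

On $H=\Gal(\overline\Q/\Q^{\rm ab}(E[2]))$, the cocycles $x$ and $y$ are homomorphisms. They determine the classes of $x$ and $y$, because $G_K/H$ has a normal subgroup of order $3$ with no invariants in $W\oplus W'$. Call $(x,y)$ \emph{nondegenerate} if the form
\[c(g,g')=\langle x(g),y(g')\rangle+\langle x(g'),y(g)\rangle\qquad(g,g'\in H)\]
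is not identically zero.

\begin{lem}\label{gov}
The function $f$ is invariant under conjugation by $G_K$, and has the following properties.
\begin{enumerate}
\item[(1)] Let $v\notin S$, let $\chi:G_v\to\F_2$ be a character, and let $x'$ be a cochain on $G_v$ with $dx'=\chi\cup x$. If $v\notin\cP$, assume that $\chi$ and $x'$ are unramified. Then $\inv_v(x'\cup y+\chi\cup\varepsilon)$ is $0$ if $\chi$ is unramified, and is $f(\Fr_v)$ otherwise.
\item[(2)] If $(x,y)$ is nondegenerate, then $(-1)^f=\sum c_\rho\rho$ on its domain, with $|c_\rho|\le1$. Here $\rho$ runs over irreducible characters of degree greater than one of a group $\Gal(L/F')$ of order at most $6(\#\mathfrak b)^5$. The field $L$ is a $2$-extension of $F(E[2])$, ramified only in $S$ and where $\Psi$ ramifies.
\end{enumerate}
\end{lem}

\begin{proof}
For $v\notin\cP$, the cocycle in (1) is inflated from $\widehat\Z$, and so is trivial. For $v\in\cP$, the cochain $x'$ differs from $\chi\cup a_v$ by a coboundary. The class is therefore $\chi\cup\varepsilon_v$, which proves (1).

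Let $G_K$ act on $\F_2\oplus(E[2]\otimes\mathfrak b)\oplus\F_2$ by
\[g(t,w,u)=\big(t+\langle x(g),gw\rangle+\varepsilon(g)u,\ gw+y(g)u,\ u\big).\]
Then $f(g)=0$ exactly when $g$ fixes a vector with $u=1$, so $f$ is a class function. Let $L$ be the extension of $F(E[2])$ cut out by this action. It has the stated degree and ramification. If $c(g,g')=1$, the commutator $z=[g,g']$ acts by $t\mapsto t+u$. It is central, and multiplication by $z$ changes the sign of $(-1)^f$. Extend $(-1)^f$ by zero to $\Gal(L/F')$. Only characters with $\rho(z)=-\rho(1)$ occur in it, and these are not linear because $z$ is a commutator.
\end{proof}

\subsection{Nondegeneracy}
For $B=\cO/2$, call a class \emph{primitive} if its image modulo $\pi$ is nonzero.

\begin{lem}\label{nondeg}
Let $K=\Q$, $B=\cO/2$ and $\Psi=\eta$, with $\eta^2\ne1$. Let $x$ be primitive.
\begin{enumerate}
\item[(1)] For $1\le J\le e$, at most $(\#\kappa)^{1+J/2}$ classes $y$ killed by $\pi^J$ make $(x,y)$ degenerate.
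\item[(2)] If $\eta^4\ne1$ and $y$ is primitive, then $(x,ay)$ is nondegenerate for some $a\in\cO$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\zeta$ generate the image of $\eta$. By \eqref{H}, the image of $H$ under $(x,y)$ is $E[2]\otimes U$, for a subgroup $U\subset B^2$ stable under $(\zeta,\zeta^{-1})$. Its first projection is an ideal not contained in $\pi B$, so it is $B$. Degeneracy means that
\[\lambda(b_1b_2'+b_1'b_2)=0\quad\text{for all }(b_1,b_2),(b_1',b_2')\in U.\]

Suppose that this holds. Then $U$ contains no $(0,b)$ with $b\ne0$. So $U$, and hence $y$, is determined by the element $b$ with $(1,b)\in U$. If $\pi^Jy=0$, then $b\in\pi^{e-J}B$, which is dual to $\cO/\pi^J$. Degeneracy makes $b$ annihilate the span $\Sigma\subset\cO/\pi^J$ of the elements $\zeta^i-\zeta^{-i}$. Now $\Sigma+\zeta\Sigma$ is the ideal generated by $\zeta^2-1$, which has index at most $(\#\kappa)^2$. Thus $\#\Sigma\ge(\#\kappa)^{J/2-1}$, proving (1).

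If every $(x,ay)$ is degenerate, then $b_1b_2'=b_1'b_2$ on $U$. A group is not a union of two proper subgroups, so $U$ contains a pair of units. Comparing this pair with its multiple by $(\zeta,\zeta^{-1})$ gives $\zeta^2\equiv1\bmod2$. This forces $\zeta^4=1$.
\end{proof}

\begin{lem}\label{face}
Let $\ell_1,\ell_1',\dots,\ell_k,\ell_k'\in\cP\setminus S$ be distinct, with $k\ge1$, and let $G_0$ be the Galois group of $\Q(\sqrt{\ell_1\ell_1'},\dots,\sqrt{\ell_k\ell_k'})$. Suppose that $B=B_0[G_0]$, that $\lambda(\sum b_gg)=\lambda_0(b_1)$, and that $\Psi$ is the tautological character times a $B_0$-valued character unramified outside $S$. Let $x_0,y_0$ be the images of $x,y$ under the augmentation $B\to B_0$.

If $(x_0,y_0)$ is nondegenerate, then so is $(x,y)$, and $\ell_1\mid m(\rho)$ for every $\rho$ occurring in Lemma \ref{gov}(2).
\end{lem}

\begin{proof}
Choose $g,g'\in H$ on which the form for $(x_0,y_0)$ is $1$. Let $\iota_i$ be an inertia element at $\ell_i$ that is nontrivial in $G_0$, and put $g''=[\iota_1,[\iota_2,\dots,[\iota_k,g]]]$. Then $x(g'')$ and $y(g'')$ are $x(g)$ and $y(g)$ multiplied by the norm element of $G_0$. Hence $c(g'',g')=1$. So $z=[g'',g']$ lies in the normal subgroup of $\Gal(L/F')$ generated by $\iota_1$, and a character with $\rho(z)=-\rho(1)$ ramifies above $\ell_1$.
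\end{proof}

\subsection{A Bound Uniform in $\eta$}
In counting cyclic summands of $\Sel(d,\eta)$, we regard each copy of $\cO[1/2]/\cO$ as a summand of infinite length.

\begin{prop}\label{moment}
Let $\eta^2\ne1$, $r\ge1$ and $1\le J\le\min(e,\lceil4\log_2\cL\rceil)$. In a cell $d_0P_1$ with $d_0$ not exceptional, the proportion of $d$ for which $\Sel(d,\eta)$ has at least $r$ summands of length at least $e+J$ is at most
\[2(\#\kappa)^{1+J/2-Jr}+\delta_X^{1/2}.\]
\end{prop}

\begin{proof}
The groups $V=\Sel(d_0q,\eta)[2]$ and $V'=\Sel(d_0q,\eta^{-1})[2]$ do not depend on $q\in P_1$. They lie in the Selmer groups of the abelian variety $E^{(d_0q)}\otimes\Z[\eta]$ and its dual. So there are Cassels--Tate pairings $C_q:V\times V'\to\F_2$. For $x\in V$ and $y\in V'$, the class $x\cup y$ vanishes locally, hence globally, and $f$ is defined. We claim, as in \cite{Sm1,Mo}, that
\begin{equation}\label{CT}
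C_q(x,y)+C_{q_0}(x,y)=f(\Fr_q)+f(\Fr_{q_0}).
\end{equation}
By \cite[\S12.2]{PS}, $C_{q_0}(x,y)=\sum_v\inv_v((\tilde x-\tilde x_v)\cup y-\beta)$. Here $\tilde x$ is a cochain lifting $x$ to the $4$-torsion, $\tilde x_v$ is a local Kummer cocycle lifting $x$, and $d\beta=d\tilde x\cup y$. Twisting by the character $\chi$ of $\Q(\sqrt{qq_0})$ adds $\chi\cup x$ to $d\tilde x$, so we add $\chi\cup\varepsilon$ to $\beta$. The terms at $v\in S$ do not change. For $v\notin S$, the cocycle $\tilde x_v$ changes by a cochain $x'$ as in Lemma \ref{gov}(1). This gives \eqref{CT}.

Let $y\in V'[\pi^J]$, so that we may take $\mathfrak b=\pi^{e-J}B$, and suppose that $(x,y)$ is nondegenerate. The part $P_1$ is cut out by quadratic characters unramified outside $S$. The twists by these of the characters in Lemma \ref{gov}(2) are admissible, and satisfy $m(\rho)\mid d_0$. As $d_0$ is not exceptional, the mean of $(-1)^{C_q(x,y)}$ over $P_1$ is $O(D\delta_X\exp(\cL^2))$.

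Let $n(q)$ be the number of primitive classes $x\in V/\pi^JV$ with $C_q(x,V'[\pi^J])=0$. Then
\[n(q)=\frac1{\#V'[\pi^J]}\sum_{x\ \rm primitive}\ \sum_{y\in V'[\pi^J]}(-1)^{C_q(x,y)}.\]
By \eqref{GW}, $\#(V/\pi^JV)=\#V'[\pi^J]\le\exp(O(J\cL))$. Lemma \ref{nondeg}(1) now bounds the mean of $n(q)$ by $(\#\kappa)^{1+J/2}+\delta_X^{1/2}$. On the other hand, $r$ summands of length at least $e+J$ give a submodule $(\cO/2)^r$ of $V\cap\pi^J\Sel(d_0q,\eta)$. It is orthogonal to $V'[\pi^J]$, so $n(q)\ge\frac12(\#\kappa)^{Jr}$ for such $q$.
\end{proof}

\section{Selmer Groups at a Fixed Character}\label{s4}

Fix $\eta$ with $\eta^2\ne1$. In this section we enlarge $F$ inside $F_\infty$ so that $\eta$ is a character of $\Gal(F/\Q)$, and choose $N$ and $\cP$ accordingly.

\begin{thm}\label{fixed}
The group $\Sel(d,\eta)$ is finite for almost all $d$.
\end{thm}

\subsection{A Matrix for a Cell}
Call $d$ \emph{generic} if no nonzero class in $\Sel(d,\eta^{\pm1})[\pi]$ vanishes over $F(E[2^\infty])$.

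\begin{lem}\label{generic}
Almost all $d$ are generic.
\end{lem}

\begin{proof}
The classes $x\in H^1(\Q,E[2]\otimes\kappa(\eta^{\pm1}))$ that vanish over $F(E[2^\infty])$ are unramified outside $N$, so there are finitely many. If $x\ne0$, it is nonzero over $F(E[2])$. Hence $x(\Fr_\ell)\ne0$ for a positive density of primes $\ell$ split completely in that field. Almost every $d$ has such a divisor $\ell$. At $\ell$, the local condition for $E^{(d)}$ meets the unramified classes trivially \cite[Lemma 2.11]{MR3}, and so excludes $x$.
\end{proof}

Fix a cell of dimension $h$ containing a generic $d_1$. Let $G$ be the Galois group of the field generated by all $\sqrt{d/d_1}$ with $d$ in the cell, and let $\chi_d$ be the character of $G$ attached to $d/d_1$. Let $R=\cO[G]$, with Galois action by $\eta$ times the tautological character. Its dual $R^\vee$ is defined in the same way with $\eta^{-1}$. The pairing $(r',r)$ is $\lambda$ of the coefficient of $1$ in $r'r$. A bar denotes reduction modulo $2^{h+2}$.

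Put $V=E^{(d_1)}[2^{h+2}]$, and fix $t\in V$ of maximal order. Let $\Omega$ be the extension of $F$ cut out by $V$ and $R$. If $p\notin S$ splits completely in $\Omega$, then $H^1(\Q_p,V\otimes R)=\Hom(G_p,V\otimes R)$. Let $\iota$ generate tame inertia. Call $x$ \emph{relaxed} if $x(\iota)\in t\otimes R$, and define $\alpha_p(x),\beta_p(x)\in\bar R$ by
\[\alpha_p(x)=\langle t,x(\Fr_p)\rangle,\qquad x(\iota)=t\otimes\beta_p(x).\]
We do the same for $R^\vee$. The tame symbol formula gives, for a suitable $\iota$,
\begin{equation}\label{tame}
\inv_p(x\cup y)=(\alpha_p(y),\beta_p(x))+(\beta_p(y),\alpha_p(x))\in\Z/2^{h+2}.
\end{equation}
The annihilator of the relaxed classes consists of the relaxed classes with $\alpha_p=\beta_p=0$. Given a set of such \emph{auxiliary primes}, let $\mathcal H(R)$ be the Selmer group of $V\otimes R$ with the relaxed condition at each of them.

\begin{prop}\label{matrix}
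Let $s=\dim_\kappa\Sel(d_1,\eta)[\pi]$, so that $s\ll\cL$. There are $s$ auxiliary primes for which $\alpha:\mathcal H(R)\to\bar R^s$ is bijective, and likewise for $R^\vee$. Let $M=\beta\alpha^{-1}\in M_s(\bar R)$. The corresponding map for $R^\vee$ is minus the adjoint of $M$. For each $d$ in the cell, the matrix $M(d)=\chi_d(M)\in M_s(\bar\cO)$ has kernel isomorphic to $\Sel(d,\eta)[2^{h+2}]$.
\end{prop}

\begin{proof}
A nonzero $x\in\Sel(d_1,\eta^{\pm1})[\pi]$ is nonzero over $F(E[2^\infty])$. It remains so after adjoining a Galois $2$-extension of $\Q$, since $G_\Q$ does not act on its image through a $2$-group. So $x(G_\Omega)$ is a nonzero $S_3$-module, and $g\mapsto\langle t,x(g)\rangle$ is a nonzero homomorphism on $G_\Omega$. Given one such class for each sign, some $g$ lies outside both kernels. By Chebotarev's theorem and \eqref{GW}, we can therefore choose $s$ primes successively so that $\alpha$ is injective on both groups $\Sel(d_1,\eta^{\pm1})[\pi]$. By the Greenberg--Wiles formula, the relaxed Selmer groups modulo $\pi$ then have dimension $s$. They thus coincide with these two groups.

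Suppose that $\alpha$ has a nonzero kernel on $\mathcal H(R)$. This kernel contains a nonzero $G$-invariant class, which comes from $R^G\simeq\cO(\eta)$. That class satisfies the local conditions for $R^G$, because $R^G$ is locally a direct summand of $R$ at every place of $S$. A nonzero multiple of it is killed by $\pi$, which contradicts the last paragraph. So $\alpha$ is injective, and the same holds for $R^\vee$.

By Poitou--Tate duality, the images of $\mathcal H(R)$ and $\mathcal H(R^\vee)$ under $(\alpha,\beta)$ are exact annihilators for \eqref{tame}. Counting shows that both maps $\alpha$ are bijective, and the assertion on adjoints follows.

Finally, $\chi_d$ maps $\mathcal H(R)$ to the relaxed Selmer group for $E^{(d)}$ and $\eta$. On that group $\alpha$ is injective, because its $\pi$-torsion does not depend on $d$. So there too $\alpha$ is bijective, and $\beta\alpha^{-1}=M(d)$. The kernel of $\beta$ is the usual Selmer group.
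\end{proof}

\subsection{Higher Congruences}
Let $r_j(d)$ be the number of summands of $\Sel(d,\eta)$ of length at least $je$. For $j\le h+2$ it is the number of elementary divisors of $M(d)$ divisible by $2^j$.

\begin{prop}\label{step}
Let $3\le j\le h$. Let $Z$ be the set of $d$ in the cell for which $M(d)$ has a given value modulo $2^j$, and let
\[Z'=\{d\in Z:\ r_{j-2}(d)=r_{j+2}(d)>0\}.\]
Then $\#Z'-\#(Z\setminus Z')$ is at most $\delta_X^{2^{-h-1}}$ times the size of the cell.
\end{prop}

We give the proof for $\eta^4\ne1$. For $\eta$ of order $4$ the partitions are first refined, and the argument is completed in Appendix A.

\begin{proof}
We may assume that there is some $d_2\in Z'$. Choose $v,w\in\cO^s$, nonzero modulo $\pi$, with $M(d_2)v\equiv0$ and $w^{\rm t}M(d_2)\equiv0$ modulo $2^{j+2}$. For $d\in Z$ the same congruences hold modulo $2^j$. For $d\in Z'$ we have
\begin{equation}\label{van}
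w^{\rm t}M(d)v\equiv0\bmod2^{j+2}.
\end{equation}
Indeed, in bases that diagonalize $M(d)$ the left side is $\sum w_im_iv_i$. Either $2^{j+2}\mid m_i$, or else $m_i\mid2^{j-2}$, in which case $4\mid w_i$ and $2^j\mid m_iv_i$.

The classes $\alpha^{-1}(v)$ and $\alpha^{-1}(w)$ have primitive images $x_0,y_0$ with coefficients in $\cO/2$. By Lemma \ref{nondeg}(2), we may multiply $w$ by a scalar so that $(x_0,y_0)$ is nondegenerate. Put
\[\omega(d)=\exp\big(2\pi i\,\lambda(w^{\rm t}M(d)v)/2^{j+1}\big).\]
By \eqref{van}, $\omega=1$ on $Z'$. It therefore suffices to bound the mean of $1_Z\omega$.

Fix $h-j$ of the primes, and call the others $\ell=(\ell_1,\dots,\ell_{j-1})$ and $q$. Write $\EE$ for averages. Apply the Cauchy--Schwarz inequality to duplicate $q$, and detect congruences modulo $2^j$ by additive characters $\xi$ of $M_s(\cO/2^j)$. We find $q_0$ and $\xi$ such that, with $\Theta(d)=\xi(M(d))\omega(d)$,
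\[|\EE\,1_Z\omega|^2\le\big|\EE_q\EE_\ell\,1_Z(\ell,q_0)\Theta(\ell,q)\overline{\Theta(\ell,q_0)}\big|.\]
Duplicating each $\ell_i$ in turn gives the box inequality
\begin{equation}\label{box}
|\EE\,1_Z\omega|^{2^j}\le\EE_{\ell,\ell'}\,1\Big[\prod_i\{\ell_i,\ell_i'\}\times\{q_0\}\subset Z\Big]\cdot|\EE_q\,\partial\Theta|.
\end{equation}
Here $\partial\Theta$ is the alternating product of $\Theta$ over the box $\prod_i\{\ell_i,\ell_i'\}\times\{q_0,q\}$. Boxes with a repeated prime are negligible.

Consider any other box counted in \eqref{box}. Let $G_0$ be as in Lemma \ref{face}, and let $g\in G_0$ change the sign of every $\sqrt{\ell_i\ell_i'}$. Let $\tau$ generate $\Gal(\Q(\sqrt{qq_0})/\Q)$. For the vertex $d=(\ell,q_0)$, let $M'=\sum M'_\gamma\gamma$ be the image of $M$ under the map
\[\cO[G]\to\cO[G_0\times\langle\tau\rangle],\qquad\gamma\mapsto\chi_d(\gamma)\gamma.\]
The matrices at the vertices are the values of $M'$ at the $2^j$ characters, so their alternating sum is $\pm2^jM'_{g\tau}$. Thus $\xi$ drops out, and
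\[\partial\Theta=(-1)^{\lambda(w^{\rm t}M'_{g\tau}v)}.\]

Let $M''$ be the image of $M'$ over $\cO[G_0]$. All $2^{j-1}$ character values of $M''v$ and $w^{\rm t}M''$ vanish modulo $2^j$. By Fourier inversion, $M''v$ and $w^{\rm t}M''$ vanish modulo $2$. Let $B=(\cO/2)[G_0]$, let $x$ be the image over $B$ of $\alpha^{-1}(v)$, and let $y$ be $g$ times the image of $\alpha^{-1}(w)$. Then $\beta(x)=\beta(y)=0$. So $x$ and $y$ are Selmer classes, $x\cup y=0$, and we obtain a function $f$ that does not depend on $q$.

The image of $\alpha^{-1}(v)$ over $B[\tau]$ is represented by a cocycle $x+(1+\tau)x'$, where $dx'=\chi\cup x$ and $\chi$ is the character of $\Q(\sqrt{qq_0})$. The local invariants of the global cocycle $x'\cup y+\chi\cup\varepsilon$ sum to zero. At places of $S$ they vanish, since there $\chi=0$ and $x'$ satisfies the local condition. By Lemma \ref{gov}(1),
\begin{equation}\label{rec}
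\sum_{p\ \rm auxiliary}\inv_p(x'\cup y)=f(\Fr_q)+f(\Fr_{q_0}).
\end{equation}
By \eqref{tame}, the left side is $\lambda(w^{\rm t}M'_{g\tau}v)$ modulo $2$.

By Lemmas \ref{gov} and \ref{face}, $(-1)^f$ is a combination of boundedly many admissible characters, each with $\ell_1\mid m(\rho)$. Choose one prime of $F'$ above each $q$, and let $Q$ be the resulting set. By Proposition \ref{cheb}(1), none of these characters is bad for $Q$ unless $\ell_1$ lies in a fixed set of $O(\exp((\log X)^{1/5})\log X)$ primes. Hence the right side of \eqref{box} is $O_h(\delta_X\exp(\cL^2))$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Fix $r\ge1$ and a multiple $h$ of $4$, and consider a cell of dimension $h$ containing a generic element. Let $u$ be the proportion of $d$ with $r_2(d)\le r$ and $\Sel(d,\eta)$ infinite. Let $u_j$ be the proportion with $r_2(d)\le r$ and $r_{j-2}(d)>r_{j+2}(d)$. Sum Proposition \ref{step} over the matrices modulo $2^j$ with $r_2\le r$ and $r_{j-2}=r_j>0$. There are $\exp(O_h(\cL^2))$ of them, so
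\[u\le2u_j+o(1).\]
Since $u_4+u_8+\dots+u_h\le r$, we get $u\le8r/h+o(1)$.

By Proposition \ref{moment} with $J=1$ and Lemma \ref{cells}, the $d$ with $r_2(d)>r$ have upper density $O(2^{-r})$. By Lemmas \ref{cells} and \ref{generic}, the $d$ with infinite Selmer group therefore have upper density $O(r/h+2^{-r})$. Let $h\to\infty$, and then $r\to\infty$.
\end{proof}

\section{Characters of Large Order}\label{s5}

Let $\Gamma=\Gal(\Q_\infty/\Q)$, with generator $\gamma=\sigma_5$. Every $\eta$ can be written as $\eta_0\psi$, where $\eta_0$ is a character of $\Gal(F/\Q)$ and $\psi$ is a character of $\Gamma$, of order $2^n$ say. Put $\cO_0=\Z_2[\eta_0]$, with uniformizer $\varpi$, and $\Lambda=\cO_0[[\Gamma]]$. For large $n$ we have $\cO=\cO_0[\psi]$ and $e=2^{n-1}$, and we take $\pi=\psi(\gamma)-1$. Valuations are normalized by $v(2)=1$.

Let $2^r$ be the number of $2$-power roots of unity in $\cO_0$. Put $m=n+2$ and $\gamma_m=\sigma_{1+2^{m-r}}$. We fix $\eta_0$, the value $\psi(\gamma_m)\in\cO_0$, the sign of $d$, and the class of $d$ in $\Q_2^\times/\Q_2^{\times2}$. There are finitely many choices, and $n$ then determines $\psi$ up to conjugacy over $\cO_0$.

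\subsection{The Local Condition at $2$}
Put $T_0=T_2(E^{(d)})\otimes\cO_0(\eta_0)$, $V=T_0[1/2]$ and $\bH=H^1(\Q_2,T_0\otimes\Lambda)$. The $\Lambda$-module $\bH$ has rank two. Its torsion, and the corresponding $H^2$, are finitely generated over $\Z_2$. Hence, if $u,u'\in\bH$ form a basis of the localization $\bH_{(\varpi)}$, their specializations span a submodule of bounded colength in $H^1(\Q_2,T_0\otimes\cO(\psi))$ for large $n$.

For $w\in\bH$, let $\xi_\psi(w)$ be its image in the $\cO[1/2]$-line $H^1(\Q_2,V\otimes\psi)/H^1_f$. Fix $n_\infty\in\widehat\Z$. By \emph{near $n_\infty$} we mean for all large $n$ in some neighbourhood of $n_\infty$.

\begin{lem}\label{regular}
The valuations on these lines can be normalized so that the following holds for each $w\in\bH$. Near $n_\infty$, either $\xi_\psi(w)$ is always zero, or $v(\xi_\psi(w))=a(w)+O(1/e)$ for a constant $a(w)$.
\end{lem}

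\begin{proof}
Let $\zeta=\zeta_{2^m}$, and let $D_0$ be an $\cO_0$-lattice in ${\rm Fil}^0D_{\rm dR}(V)$. The dual exponential identifies our line with $\mathbf e(\Q_2(\zeta+\zeta^{-1})\otimes D_0)$, where $\mathbf e$ is the projector onto a fixed eigenvalue of $\gamma_m$.

Let $U$ be the $\Z_2$-span of the odd powers of $\zeta$, and put $Y=\zeta^4-1$. For $i=1,3$ we have
\[(\gamma-1)\zeta^iY^k\equiv\zeta^iY^{k+1}\bmod(2,Y^{k+2})U.\]
Also $(\gamma-1)^eU=2U=Y^eU$. So $(\gamma-1)^kU=Y^kU$ for all $k$. Consequently the valuation on our line defined by the lattice $U\otimes D_0$ agrees, to within $1/e$, with the least valuation of the coordinates in a $\Z_2$-basis of $D_0$. It suffices to study the coordinates of $2^m\mathbf e\exp^*(w_m)$, where $w_m\in H^1(\Q_2(\zeta),V)$ is the image of $w$.

We use Fontaine's notation $\theta$, $\varphi$, $[\varepsilon]$. By \cite[Th\'eor\`eme IV.2.1]{CC}, there is an element $y$ of the overconvergent $(\varphi,\Gamma)$-module $D^\dagger(V)$ such that, for large $m$,
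\[2^m\exp^*(w_m)={\rm HT}(\theta\varphi^{-m}y).\]
Here ${\rm HT}:\C_2\otimes V\to\C_2\otimes D_0$ is the Hodge--Tate projection. Write $y=\sum_{i\bmod2^r}y_i$ with $y_i\in[\varepsilon]^i\varphi^rD^\dagger(V)$. Then ${\rm HT}(\theta\varphi^{-m}y_i)$ lies in $\zeta^i\Q_2(\zeta^{2^r})\otimes D_0$, where $\gamma_m$ acts as $\zeta_{2^r}^i$. Therefore
\[2^m\mathbf e\exp^*(w_m)=\sum_i\mathbf e_i\,{\rm HT}(\theta\varphi^{-m}y_i),\]
for orthogonal idempotents $\mathbf e_i\in\Q_2(\zeta_{2^r})\otimes\cO_0$ independent of $m$.

Let $\breve\Q_2=W(\overline\F_2)[1/2]$. It is complete, discretely valued, and has the same residue field as $\C_2$. So every finite-dimensional $\breve\Q_2$-subspace of $\C_2$ has a basis whose valuations are distinct modulo $\Z$. Each coordinate of the map $\sum\mathbf e_i{\rm HT}$ on $V^{2^r}$ can thus be written as $\sum_kb_kl_k$, with $l_k\in\Hom(V^{2^r},\breve\Q_2)$ and the $v(b_k)$ distinct modulo $\Z$. The corresponding coordinate of our element is
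\[\sum_kb_k\,\theta\varphi^{-m}z_k(m),\qquad z_k(m)=(\varphi^m\circ l_k)\big((y_i)_i\big).\]
The $z_k(m)$ are linear combinations of finitely many fixed overconvergent Witt vectors, with coefficients in $\breve\Q_2$ that depend continuously on $m\in\widehat\Z$.

For an overconvergent $z=\sum_{i\ge i_0}2^i[x_i]$ with $x_{i_0}\ne0$, one has $v(\theta\varphi^{-m}z)=i_0+2^{-m}v(x_{i_0})$ for large $m$. Suppose that some $z_k(n_\infty+2)$ is nonzero. Terms with different $k$ cannot cancel, so the least valuation of the coordinates is $a(w)+O(2^{-m})$ near $n_\infty$.

Suppose instead that all the $z_k(n_\infty+2)$ vanish. The common kernel of the forms $\varphi^m\circ l_k$ is the sum of the spaces $\varphi^m\ker(\mathbf e_i{\rm HT}|_{\breve\Q_2\otimes V})$. Each of these is a $\breve\Q_2\otimes\cO_0$-submodule stable under the inertia group of $\Q_2(\zeta_{2^r})$. That group does not act on $T_2(E)$ by scalars, since the Hodge--Tate weights are distinct. So there are finitely many such submodules. The common kernel is therefore locally constant in $m$, and all $z_k(m)$ vanish near $n_\infty$.
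\end{proof}

\begin{lem}\label{line}
There are $u,u'\in\bH$ forming a basis of $\bH_{(\varpi)}$, and $\nu\in(0,\infty]$ with $\nu>1$ or $\nu\notin\Z\,v(\varpi)$, such that
\[c_\psi=\xi_\psi(u)/\xi_\psi(u')\quad\text{satisfies}\quad v(c_\psi)=\nu+O(1/e)\quad\text{near }n_\infty.\]
Moreover, $u-c_\psi u'$ spans a submodule of bounded colength in $H^1_f(\Q_2,T_0\otimes\cO(\psi))$.
\end{lem}

\begin{proof}
Start with any basis. The map $\xi_\psi$ cannot kill both of its elements. After interchanging them if necessary, Lemma \ref{regular} gives the formula with some $\nu\in[0,\infty]$.

Suppose that $\nu=v(\varpi^k)\le1$. Then $\pi^Cc_\psi/\varpi^k\in\cO$ for some constant $C$. The rings $\cO/\varpi$ are larger and larger quotients of the compact ring $\kappa[[\gamma-1]]$. So, along a sequence of $n$ tending to $\infty$ and to $n_\infty$, these elements converge modulo $\varpi$ to the reduction of some $f\in\Lambda$. Replace $u$ by $(\gamma-1)^Cu-\varpi^kfu'$. Now $e(v(c_\psi)-\nu)\to\infty$ along the sequence. By Lemma \ref{regular}, the new value of $\nu$ is strictly larger. The process therefore stops after finitely many steps. The last assertion holds because $c_\psi\in\cO$.
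\end{proof}

\subsection{Passing to Higher Layers}
By the compactness of $\widehat\Z$, there is a modulus $t$ such that Lemma \ref{line} holds, with fixed $u,u',\nu$, for the large $n$ in each class modulo $t$. We take one $t$ for all the finitely many choices made above. A \emph{family} is the set of characters $\eta_0\psi$ with given $\eta_0$, $\psi(\gamma_m)$ and $n\bmod t$. Let $b(d)\ge1$ be the number of primes of $\Q_\infty$ dividing $Nd$.

\begin{prop}\label{tail}
There is a constant $c_0>0$ with the following property. If
\[b(d)+\len_\cO\big(2\Sel(d,\eta)\big)\le c_0e,\]
then $\Sel(d,\eta')$ is finite for every $\eta'=\eta_0\psi'$ in the family of $\eta=\eta_0\psi$ such that the order of $\psi'$ is at least that of $\psi$.
\end{prop}

\begin{proof}
By taking $c_0$ small we may assume that $e$ is large. By \eqref{GW} we may work with the inverse characters. Let $\mathbf A=\Hom(T_0\otimes\Lambda,\mu_{2^\infty})$. Let $\mathcal Y$ be the Pontryagin dual of the group of classes in $H^1(\Q,\mathbf A)$ that are unramified outside $Nd$ and trivial at $\infty$. Local duality gives a map $\bH\to\mathcal Y$. Put
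\[\mathcal Y_\psi=(\mathcal Y\otimes_{\Lambda,\psi}\cO)/(u-c_\psi u').\]

There are no global invariants, and $\infty$ splits completely in $\Q_\infty$. So $\mathcal Y\otimes\cO$ is dual to the Selmer group for $\eta^{-1}$ with no conditions at the divisors of $Nd$. Removing the condition at an odd $\ell\mid Nd$ increases the length by at most that of $H^0(\Q_\ell,E^{(d)}[2^\infty]\otimes\cO(\eta))$. This group is killed by $P_\ell(\psi(\Fr_\ell)^{-1})$, where $P_\ell$ is the characteristic polynomial of a Frobenius lift on $T_0$. Reducing modulo $\varpi$ shows that the $\pi$-adic order of this number is at most twice the number of primes of $\Q_\infty$ above $\ell$. With Lemma \ref{line}, we see that $\mathcal Y_\psi$ surjects onto the dual of $\Sel(d,\eta^{-1})$ with kernel of length $O(b(d))$. Hence
\begin{equation}\label{len1}
\len(2\mathcal Y_\psi)=O(c_0e).
\end{equation}

Let $\mathcal Y_0$ be the quotient of $\mathcal Y/2\mathcal Y$ dual to the classes in $H^1(\Q,\mathbf A[2])$ unramified outside $N$. The kernel of $\mathcal Y/2\mathcal Y\to\mathcal Y_0$ has order $2^{O(b(d))}$. Given our choices at $2$ and $\infty$, the module $\mathcal Y_0$ and its map from $\bH$ do not depend on $d$. Let $\mu$ and $\mu'$ be the least valuations of a coefficient of an element in the Fitting ideals of $\mathcal Y_0/\Lambda u$ and $\mathcal Y_0/\Lambda u'$ respectively.

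Let $\mathcal N$ be $\mathcal Y$ or $\mathcal Y_0$. Adjoin the column $u-c_\psi u'$ to a presentation of $\mathcal N$ and expand the maximal minors. This shows that the Fitting ideal of $(\mathcal N\otimes\cO)/(u-c_\psi u')$ is generated by elements
\begin{equation}\label{minors}
\psi(f_i)-c_\psi\psi(g_i),
\end{equation}
where $f_i,g_i\in\Lambda$ do not depend on $\psi$. The $f_i$ generate the Fitting ideal of $\mathcal N/\Lambda u$. The $g_i$, together with the $f_i$ that are minors of the original presentation, generate that of $\mathcal N/\Lambda u'$.

Take $\mathcal N=\mathcal Y_0$. If $\nu\notin\Z\,v(\varpi)$, the two terms of \eqref{minors} cannot cancel for large $e$. If $\nu>1$, then $c_\psi$ kills $\mathcal Y_0\otimes\cO$, and $\mu\le\mu'+1<\mu'+\nu$. In both cases $\mu\ne\mu'+\nu$, and
\begin{equation}\label{len2}
\len(\mathcal Y_\psi/2\mathcal Y_\psi)\le e\min(\mu,\mu'+\nu)+O(b(d)).
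\end{equation}

Now take $\mathcal N=\mathcal Y$. Since $\mathcal Y$ surjects onto $\mathcal Y_0$, the coefficients of $f_i$ and $g_i$ have valuations at least $\mu$ and $\mu'$ respectively. Put $\delta=\frac14\min(|\mu-\mu'-\nu|,v(\varpi))$. If $c_0$ is small, then by \eqref{len1} and \eqref{len2} some element \eqref{minors} has valuation at most $\min(\mu,\mu'+\nu)+\delta$. Observe that if $f\in\Lambda$ and $v(\psi(f))<v(\varpi)$, then $e\,v(\psi(f))$ is the order of vanishing of $f\bmod\varpi$ at $\gamma=1$. In that case $v(\psi'(f))\le v(\psi(f))$.

If $\mu<\mu'+\nu$, then $v(\psi(f_i))\le\mu+\delta$, and hence
\[v(\psi'(f_i))\le\mu+\delta<v(c_{\psi'}\psi'(g_i)).\]
If $\mu>\mu'+\nu$, then $v(\psi(g_i))\le\mu'+2\delta$, and hence
\[v(c_{\psi'}\psi'(g_i))\le\mu'+\nu+3\delta<v(\psi'(f_i)).\]
In either case $\mathcal Y_{\psi'}$ has nonzero Fitting ideal. It is therefore finite, and so is $\Sel(d,\eta')$.
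\end{proof}

\section{Twists of Minimal Rank}\label{s6}

\subsection{Proof of the Main Theorem}
We first prove Theorem \ref{main}(i). Fix a large $n_1$. Theorem \ref{fixed} disposes of the finitely many $\eta=\eta_0\psi$ with $n<n_1$ and $\eta^2\ne1$.

Next consider the characters with $n\ge n_1$ and $e\le2^t(\log X)^4$. They involve $O(\cL)$ values of $n$, and $O(1)$ conjugacy classes over $\Q_2$ for each $n$. Apply Proposition \ref{moment} with $r=1$ and $J=\min(e,\lceil4\log_2\cL\rceil)$, sum over the classes, and use Lemma \ref{cells}. Apart from
\[O\Big(\sum_{n\ge n_1}2^{-2^{n-2}}+o(1)\Big)X\]
values of $d$ in $[-X,X]$, each of these groups $\Sel(d,\eta)$ is killed by $2\pi^J$ and has $O(\cL)$ generators. In particular it is finite, and $2\Sel(d,\eta)$ has length $O(\cL^2)$.

Only $O(2^{-k}X\log X)$ integers up to $X$ have a prime factor congruent to $\pm1$ modulo $2^k$. It follows that $b(d)\le(\log X)^3$ for all but $o(X)$ values of $d$. Every family has a member with $(\log X)^4\le e\le2^t(\log X)^4$, so Proposition \ref{tail} gives finiteness for all the remaining characters. Letting $n_1\to\infty$ proves the first assertion of (i).

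Consequently the Mordell--Weil rank does not grow above the maximal multiquadratic subfield $F^{(2)}$ of $F_\infty$. If $d$ has two prime factors not dividing $N$, their inertia groups show that $E^{(d)}(F_\infty)$ has no odd torsion. It has no $2$-torsion by \eqref{H}. For $P\in E^{(d)}(F_\infty)$ and $\sigma\in\Gal(F_\infty/F^{(2)})$, the torsion point $\sigma P-P$ is therefore zero. This completes (i).

For the other parts we quote the following results.
\begin{enumerate}
\item[(a)] For every $E/\Q$, almost all twists have $2^\infty$-Selmer corank at most one \cite[Theorem 1.1]{Sm3}.
\item[(b)] If an elliptic curve over $\Q$ has $2^\infty$-Selmer corank at most one, this corank equals its analytic and algebraic ranks, and its Tate--Shafarevich group is finite \cite{OA1}. For curves with complex multiplication see also \cite{BT,FW}. Such a curve satisfies the Birch--Swinnerton-Dyer formula \cite{OA2}.
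\item[(c)] Let $g$ be a CM newform of weight two and any character. If the Bloch--Kato Selmer group of a $2$-adic representation $V_g(1)$ vanishes, then $L(g,1)\ne0$ \cite[Theorem 3.1]{BT}. If $L(A_g,1)\ne0$, the modular abelian variety $A_g$ satisfies the full Birch--Swinnerton-Dyer conjecture \cite[Corollary 8]{BF}.
\end{enumerate}

The corank of $\Sel_{2^\infty}(E^{(d)}/\fF)$ is the sum of the $\Z_2[\eta]$-coranks of $\Sel(d,\eta)$ over the characters of $\Gal(\fF/\Q)$. So (ii) follows from (i) on applying (a) and (b) to the finitely many curves $E\otimes\chi$ with $\chi^2=1$.

Suppose that $E$ has complex multiplication. The Weil restriction of $E^{(d)}$ from $\fF$ to $\Q$ is isogenous to a product of the curves $E^{(d)}\otimes\chi$ and of varieties $A_g$, where $g$ is attached to $E^{(d)}\otimes\eta$ with $\eta^2\ne1$. By (i) and (c), each $A_g$ has analytic rank zero and satisfies the full conjecture. The elliptic factors satisfy it by (b). The conjecture is invariant under isogeny and Weil restriction \cite{Mi}, which gives (iii). \qed

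\subsection{Rank-One Twists}
We now prove Theorem \ref{main2}. Here $\Q(E[2])=\Q(\sqrt[3]{18},\sqrt{-3})$, so \eqref{H} holds for $F=\Q$. Write $d=ud'$ with $u\in\{\pm1,\pm2\}$ and $d'\equiv1\bmod4$. The conductor $N'$ of $E^{(d')}$ is $3^5$ times an odd square. Hence the root numbers of $E^{(d)}$ and $E^{(2d)}$ have product $\left(\frac2{N'}\right)=-1$. If $d>0$ and $d\equiv1\bmod12$, then $E^{(d)}$ has the same root number as $E$, namely $+1$. Theorem \ref{main} now gives the assertions on ranks and on the orders of the Tate--Shafarevich groups.

We finish as in \cite{DL}. The reduction of $E^{(d)}$ at $2$ is potentially supersingular, so $\Sel_{2^\infty}(E^{(d)}/\Q_\infty)$ has positive $\Z_2[[\Gamma]]$-corank \cite[Theorem 1.7]{Gr}. Its $2$-torsion is thus infinite, and is the increasing union of the groups $\Sel_{2^\infty}(E^{(d)}/\Q_n)[2]$. The Mordell--Weil group accounts for only one dimension of each. \qed

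\section{Appendix A: Characters of Order Four}

We prove Proposition \ref{step} for $\eta$ of order $4$. Then $\cO=\Z_2[i]$, and we take $\lambda$ to be the real part. Let $K'$ be the field cut out by $\eta$, and $K$ its quadratic subfield.

For each $q\in\cP$, choose a prime $\fq$ of $K$ above $q$ and an element $\mu_q\in K^\times$ whose divisor away from $N$ is $\fq$. We refine the partitions according to the image of $\mu_q$ in $\prod_{v\in S}K_v^\times/K_v^{\times2}$ and the class of $N_{K/\Q}(\mu_q)/q$ modulo squares. There are still $\exp(O(\cL))$ parts.

Let $L_1$ be generated over $K$ by the $\sqrt{d/d_1}$, and by the square roots of $\mu_q\mu_{q'}$ and its conjugate for $q,q'$ in the same part of the cell. Then $L_1/\Q$ is Galois, and $L_1/K$ is split above $S$ and unramified outside $\cP$. As $K'/K$ ramifies somewhere above $S$, we have $L_1\cap K'=K$. Let $c$ generate $\Gal(L_1K'/L_1)$, and put
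\[R=\Z_2[\Gal(L_1K'/\Q)]/(1+c),\]
with Galois action by left multiplication. The lattice $R$ is self-dual for the form in which group elements, up to sign, are orthonormal.

The proof of Proposition \ref{matrix} applies to $R$, with $G=\Gal(L_1K'/K')$ acting on the right. Indeed $R$ is free over $\Z_2[G]$, and $R^G\simeq\cO(\eta)$ is locally a direct summand at the places of $S$. We obtain $M\in M_s(\bar R)$ with $(w,Mv)=-(v,Mw)$. Its images $M(d)$ under $\gamma\mapsto\chi_d(\gamma)\eta(\gamma)$ are skew-Hermitian.

In the proof of Proposition \ref{step} we may therefore take $w$ to be the complex conjugate of $iv$. We now define $\omega$ with denominator $2^{j+2}$ in place of $2^{j+1}$. It still equals $1$ on $Z'$, by \eqref{van}, and \eqref{box} is unchanged. It remains to compute $\partial\Theta$.

Let $\mu=\mu_q\mu_{q_0}$, with conjugate $\mu'$. Put
\[K_0=K(\sqrt{\ell_1\ell_1'},\dots,\sqrt{\ell_{j-1}\ell_{j-1}'}),\qquad K_1=K_0(\sqrt\mu),\qquad K_2=K_1(\sqrt{\mu'}).\]
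Note that $\mu\mu'\in qq_0\Q^{\times2}$. We have $\Gal(K_2K'/K')=G_0\times\langle a,a'\rangle$, where $a$ changes the sign of $\sqrt\mu$ only, and $a'$ that of $\sqrt{\mu'}$ only. Choose $\sigma$ with $\eta(\sigma)=i$ that fixes every $\sqrt{\ell_k\ell_k'}$ and interchanges $\sqrt\mu$ and $\sqrt{\mu'}$. Then $\sigma^2=c$ and $\sigma a=a'\sigma$, and $G_0$ is central. Identify $\cO$ with $\Z_2[\sigma]$.

Let $M'$ be the image of $M$ over $\Z_2[\Gal(K_2K'/\Q)]/(1+c)$, twisted as before by the character of the vertex $(\ell,q_0)$. Put $h_\gamma=(v\gamma,M'v)$. Then $h_{\gamma^{-1}}=h_{c\gamma}=-h_\gamma$. The alternating sum of $\lambda(w^{\rm t}M(d)v)$ over the box is $\pm2^j(h_{\sigma ga}+h_{\sigma ga'})$. Since $(\sigma ga)^{-1}=c\sigma ga'$, the two terms are equal, and
\begin{equation}\label{quartic}
\partial\Theta=(-1)^{h_{\sigma ga}}.
\end{equation}

By Shapiro's lemma, $\alpha^{-1}(v)$ gives a class $x_2\in H^1(K_2,E[2])$. Its coordinates $\alpha$ and $\beta$ at the primes above the auxiliary primes are the coefficients of $v$ and $M'v$ modulo $2$. Above $S$, this class and its conjugates lie in the Kummer images for the twist of $E^{(d_1)}$ by $K'/K$, which are isotropic.

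\begin{lem}\label{evens}
The number $h_{\sigma gaa'}$ is even.
\end{lem}

\begin{proof}
The element $\varsigma=\sigma gaa'$ is an involution of $K_2$. Let $K_2^+$ be its fixed field. We use the Evens norm, which can be described as follows. Make $E[2]^2\times\F_2$ a group by
\[(P,Q,t)(P',Q',t')=(P+P',\,Q+Q',\,t+t'+\langle P,Q'\rangle).\]
The map $(P,Q,t)\mapsto(Q,P,t+\langle P,Q\rangle)$ is an involutive automorphism that commutes with the Galois action. Twisting by it along $K_2/K_2^+$, we get a central extension of the induced module of $E[2]$ by $\F_2$. Its connecting map sends $x_2$ to a class in $H^2(K_2^+,\F_2)$. At a place split in $K_2$, this class is the cup product of the two components of $x_2$.

All places above $S$ split in $K_2/K_2^+$, because $\varsigma$ is nontrivial on $\Q(\sqrt{\ell_1\ell_1'})$. So the invariants there vanish by isotropy. Above $\cP$ the class $x_2$ is locally trivial, and at the other non-auxiliary places everything is unramified. By \eqref{tame}, the invariants above the auxiliary primes sum to $(v\varsigma,M'v)$ modulo $2$. The reciprocity law proves the lemma.
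\end{proof}

Let $x_1$, $x$ and $x_0$ be the corestrictions of $x_2$ to $K_1$, $K_0$ and $K$. Let $y$ be the translate of $x$ by $\sigma g$. As in Section \ref{s4}, $\beta(x)=\beta(y)=0$. Regard $x$ and $y$ as classes over $K$ with $B=\F_2[G_0]$, and $x_1$ as a class $x+(1+a)x'$ with coefficients in $B[a]$. The proof of \eqref{rec}, now over $K$ and with the character of $K(\sqrt\mu)$, gives
\[\sum_{\mathfrak p\ \rm auxiliary}\inv_{\mathfrak p}(x'\cup y)=f(\Fr_\fq)+f(\Fr_{\fq_0}).\]
Since $\beta(x)=0$, the coordinates $\beta(x_1)$ agree at the two primes above each auxiliary prime of $K_0$. So the left side is the pairing of $\beta(x_1)$ with any lift of $\alpha(y)=v\sigma g$. It therefore equals $(v\sigma ga(1+a'),M'v)=h_{\sigma ga}+h_{\sigma gaa'}$. By \eqref{quartic} and Lemma \ref{evens},
\[\partial\Theta=(-1)^{f(\Fr_\fq)+f(\Fr_{\fq_0})}.\]

Because $v$ is nonzero modulo $\pi$, the classes $x_0$ and $y_0=\sigma x_0$ in $H^1(K,E[2])$ are distinct and nonzero. By \eqref{H}, the pair $(x_0,y_0)$ maps $H$ onto $E[2]^2$, so it is nondegenerate. Lemma \ref{face} applies, and the last paragraph of the proof of Proposition \ref{step} finishes the argument, with $Q$ chosen above the primes $\fq$. \qed

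\section{Appendix B: Proof of Proposition \ref{cheb}}

Artin's conjecture is not available for admissible characters. We avoid it by a simple case of the faithful Artin induction of Lemke Oliver and Smith \cite{LS}. We then apply a large sieve to a high power of the sum over primes, in the manner of Linnik and of Duke and Kowalski \cite{DK}.

Let $\rho$ be bad for $Q$, and take $L$ to be the field cut out by $\rho$ and $E[2]$. Put $G=\Gal(L/F')$ and $G_1=\Gal(L/F(E[2]))$, a normal $2$-subgroup of index $3$. We shall use the standard bound $\log{\rm disc}(L)\le D^{O(1)}\log(2m(\rho))$.

\begin{proof}[Proof of (1)]
The character $\rho$ does not vanish identically outside $G_1$, so its restriction to $G_1$ is irreducible, as well as faithful. Thus $G_1$ has a unique central involution $z$. It is central in $G$ and lies in every nontrivial normal subgroup of $G_1$. Since $\rho(zg)=-\rho(g)$, Fourier expansion on the abelian groups $\langle g,z\rangle$ gives
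\[\rho=\frac1{\#G}\sum_{g\in G}\rho(g)\sum_{\vartheta(z)=-1}\overline{\vartheta(g)}\,{\rm Ind}_{\langle g,z\rangle}^G\vartheta.\]
The absolute values of the coefficients sum to at most $D$. So one of these monomial characters $\Phi$ has $|\sum_Q\Phi(\Fr_\fq)|\ge\delta_XY/D$. Every constituent of $\Phi$ is faithful on $G_1$, and hence has the same invariant $m$ as $\rho$. If there are $J$ values of $m(\rho)$, we thus obtain pairwise orthogonal monomial characters $\Phi_1,\dots,\Phi_J$ with this lower bound.

Put $a_i(\fn)=\prod_{\mathfrak p\mid\fn}\Phi_i(\Fr_{\mathfrak p})$ for squarefree ideals $\fn$ prime to $N$ and to the ramification of $\Phi_i$, and $a_i(\fn)=0$ otherwise. Let $k=\lceil(\log X)^{0.15}\rceil$ and $T=(2Y)^k$, so that $\log T\ge(\log X)^{1.05}$. Let $\mathcal N$ be the set of products of $k$ distinct primes of $Q$. In the expansion of $(\sum_Q\Phi_i)^k$, the terms with a repeated prime contribute at most $k^2D^k(\#Q)^{k-1}$, which is negligible. Hence
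\begin{equation}\label{power}
\Big|\sum_{\fn\in\mathcal N}a_i(\fn)\Big|\ge\frac{(\delta_XY/D)^k}{2\,k!}\ge T\exp(-(\log X)^{0.17}).
\end{equation}

Put $S_{ii'}=\sum_\fn a_i(\fn)\overline{a_{i'}(\fn)}\exp(-{\rm N}\fn/T)$. Comparison with $\zeta_{F'}(1+1/\log T)^{D^2}$ gives $S_{ii}\le T\exp(\cL^{O(1)})$.

For $i\ne i'$, the Dirichlet series of $a_i\overline{a_{i'}}$ is $L(s,\Phi_i\overline{\Phi_{i'}})$ times an Euler product. On $\Re s\ge3/4$ this product is holomorphic and bounded by $X^{D^{O(1)}}$: each unramified factor is at most $\exp(4D^4{\rm N}\mathfrak p^{-3/2})$, and each of the $O(\log X)$ other factors is at most $2^{D^2}$. By Mackey's formula and orthogonality, $L(s,\Phi_i\overline{\Phi_{i'}})$ is a product of Hecke $L$-functions of nontrivial characters. So it is entire, and by convexity it is at most $(X(2+|s|))^{D^{O(1)}}$ on $\Re s\ge3/4$. Mellin inversion now gives
\[|S_{ii'}|\le T^{3/4}X^{D^{O(1)}}\le T^{4/5}.\]

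Sum \eqref{power} over $i$, and apply the Cauchy--Schwarz inequality in $\fn$. Since $\#\mathcal N\ll T$,
\[J^2T^2\exp(-2(\log X)^{0.17})\ll T\sum_{i,i'}|S_{ii'}|\le JT^2\exp(\cL^{O(1)})+J^2T^{9/5}.\]
Therefore $J\le\exp((\log X)^{1/5})$.
\end{proof}

\begin{proof}[Proof of (2)]
Suppose that $m(\rho)\le\exp((\log X)^{1/4})$. Then $[L:\Q](\log{\rm disc}(L))^2=o(\log Y)$. The effective Chebotarev theorem \cite[Theorem 9.2]{LO} counts the primes of norm in our interval with Frobenius in a class $C$, with error $O(Y\exp(-(\log X)^{2/5}))$. The main term is proportional to $\#C$. The term from a possible exceptional zero is proportional to $\#C\cdot\chi_1(C)$, where $\chi_1$ is a linear character of $G$ by \cite[Theorem 3]{St}. The indicator function of $G\setminus G_1$ is a combination of linear characters, and $\rho$ is orthogonal to all linear characters. So both terms disappear from $\sum_Q\rho(\Fr_\fq)$, and $\rho$ is not bad.
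\end{proof}

\end{document}
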